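\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\ray}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\phi}{\varphi}
\title{Geometric matings of generic quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}\noindent
The quadratic mating conjecture predicts that two quadratic polynomials with locally connected Julia sets can be glued to form a rational map, unless they lie in conjugate limbs of the Mandelbrot set $\M$. We prove this for a residual set of such pairs in $\partial\M\times\partial\M$, and for almost every pair in an open dense set, with respect to harmonic measure. For these pairs the ray-equivalence classes are finite trees, the rational map is unique, and Milnor's equipotential gluing converges to it. The same holds when a generic polynomial is mated with a fixed postcritically finite one.

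The proof is based on a stability theorem. Near a pair of Misiurewicz polynomials whose mating is not of type $(2,2,2,2)$, the Thurston Algorithm of every pair of polynomials stays close to that mating for all large times, although there may be infinitely many marked points. In particular, mating is continuous at these Misiurewicz pairs.
\end{abstract}

\section{Introduction}

When $p$ and $q$ belong to the Mandelbrot set $\M$, the polynomials $P(z)=z^2+p$ and $Q(z)=z^2+q$ have connected filled Julia sets. If these are locally connected, they can be glued along opposite external angles, as proposed by Douady--Hubbard. A rational map conjugate to the resulting dynamics is called a geometric, or conformal, mating. There is none when $p$ and $q$ are in conjugate limbs. The quadratic mating conjecture predicts that there is no other obstacle; see \cite{Mi,Q} and Conjecture~2.4 in \cite{J2}. The principal constructions of geometric matings are the following:
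\begin{itemize}
\item Postcritically finite pairs are mated by Rees--Shishikura--Tan \cite{Re,Tan,Sh}, and geometrically finite pairs by Ha\"issinsky--Tan \cite{HT}.
\item A Siegel polynomial of bounded type is mated with another one by Yampolsky--Zakeri \cite{YZ}, with a specific real polynomial by Bl\'e--Valdez \cite{BV}, and with a parabolic one by Fu--Yang \cite{FY}.
\item Large classes of polynomials are mated with the Basilica by means of bubble rays \cite{AY,Du,Ya}. Further matings with periodic polynomials are obtained from captures by Mashanova--Timorin \cite{MT}.
\end{itemize}
In each case, one polynomial is geometrically finite or has a Siegel disk. Such pairs form a meager subset of $\partial\M\times\partial\M$ of harmonic measure zero. Other families of matings are constructed in \cite{J2,So} as topological maps, without a complex structure.

Milnor \cite{Mi} suggested a construction which makes sense for all $p,q\in\M$: glue the two dynamic planes along equipotential lines, and let the potential go to zero. This gives a path of rational maps $f_t$, which is expected to converge to the mating. For postcritically finite polynomials, it is a form of the Thurston Algorithm. In that case Jung \cite{J1} proved convergence, even when marked points collide, provided that the mating is not of type $(2,2,2,2)$.

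Here the same algorithm is used to construct new matings. We show that the geometric mating exists, is unique, and is the limit of $f_t$ for the following pairs from non-conjugate limbs (Theorem~\ref{Tgen}):
\begin{itemize}
\item a \textbf{residual set} of pairs in $\partial\M\times\partial\M$;
\item \textbf{almost every pair in an open dense set}, with respect to harmonic measure;
\item any fixed postcritically finite $q\neq0$, for instance the Airplane, together with a generic $p\in\partial\M$, or with almost every $p$ in an open dense set.
\end{itemize}
The underlying homeomorphisms converge uniformly as well. The hypothesis is explicit except for the size of a neighborhood: the pair must be close to a postcritically finite one, and each critical orbit that has been changed must come arbitrarily close to the $\beta$-fixed point. We do not show that the open dense set has full measure.

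With infinitely many marked points, no strict contraction of the Thurston pullback is available. It is replaced by two estimates which sustain each other. As long as $f_t$ is close to a postcritically finite mating $f_*$, the expansion of $f_*$ keeps all points of the sphere almost at rest. And as long as the points are almost at rest, the contraction in the finite-dimensional Teichm\"uller space of $f_*$ keeps $f_t$ close to $f_*$. This controls the geometry on one fixed scale for all time. Pullbacks of bounded degree carry the control to arbitrarily small scales, and a rigidity argument shows that there is only one limit.

Section~\ref{S2} describes the algorithm and the known results to be used. The stability theorem is proved in Section~\ref{S3}, and the matings are constructed in Section~\ref{S4}. Section~\ref{S5} gives the applications to generic pairs and to the continuity of mating.

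\section{Equipotential gluing}\label{S2}

The spherical metric is denoted by $d$, its disks by $B(x,r)$, and the uniform distance between two maps by $\|h-h'\|$. Let $\F$ be the family of quadratic rational maps with critical points $0,\infty$ and with a fixed point at $1$. Such a map is determined by its two critical values.

\subsection{Quadratic polynomials and generic parameters}

For $c\in\M$, let $\K_c$ be the filled Julia set of $z^2+c$, and $\Phi_c:\C\setminus\K_c\to\C\setminus\overline\D$ the B\"ottcher map. We set $|\Phi_c|=1$ on $\K_c$. The ray of angle $0$ lands at the fixed point $\beta_c$. A postcritically finite parameter is a \textbf{center} if the critical point is periodic, and a \textbf{Misiurewicz parameter} otherwise. It is \textbf{dyadic of order} $k$, if the critical value reaches $\beta_c$ after exactly $k$ steps.

The \textbf{limbs} are the components of $\M$ minus the closed main cardioid; they are relatively open in $\M$. A pair $(p,q)$ is \textbf{admissible}, if $p$ and $q$ belong to limbs which are not complex conjugates of each other. Let $\A$ be the set of admissible pairs in $\partial\M\times\partial\M$. This ignores the main cardioid itself, which is nowhere dense in $\partial\M$ and has harmonic measure zero. Finally, set
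\[
\X=\{\,c\text{ in a limb of }\M\mid\beta_c\text{ is in the closure of the critical orbit}\,\}.
\]

\begin{prop}[Generic parameters]\label{PX}
1. For $c\in\X$, the set $\K_c$ is locally connected and has empty interior.

2. For every $k$, the dyadic parameters of order $\ge k$ are dense in $\partial\M$. The set $\X\cap\partial\M$ is residual in $\partial\M$.

3. The set $\X$ has full harmonic measure.
\end{prop}

\begin{proof}[References for the proof]
1. The polynomial is not renormalizable, because small Julia sets do not contain $\beta_c$ \cite[Chapter~7]{McM}. It has no attracting or parabolic cycle, since this would attract the critical orbit, while $\beta_c$ is repelling. An irrationally indifferent cycle would have period $>1$ and would imply renormalizability. So all cycles are repelling, $\K_c$ has no interior, and it is locally connected by the Yoccoz Theorem \cite{Hu}.

2. Density follows from the Montel Theorem, since there are finitely many dyadic parameters of each order. The condition that the critical orbit comes closer than $1/n$ to $\beta_c$ is open, and it holds at dyadic parameters.

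3. For almost every parameter, all cycles are repelling and the critical orbit is dense in the Julia set. See \cite{DF} and \cite[Theorem~3.13]{Duj}, which extend work of Graczyk--\'Swi\c{a}tek and Smirnov.
\end{proof}

\subsection{Gluing as a Thurston Algorithm}\label{S22}

Fix $p,q\in\M$, and set $R_t=\exp(2^{-t})$ for $t\ge0$. Glue the domains $\{|\Phi_p|<R_t^2\}$ and $\{|\Phi_q|<R_t^2\}$ by the relation $\Phi_p(z)\Phi_q(w)=R_t^2$. The result is a Riemann sphere $S_t$. It consists of $\K_p$, $\K_q$, and an annulus $1<|\zeta|<R_t^2$ with the coordinate $\zeta=\Phi_p(z)$. The \textbf{equator} is $|\zeta|=R_t$. We identify $S_t$ conformally with $\hC$, such that the critical points of $P$ and $Q$ go to $0$ and $\infty$, and $\zeta=R_t$ goes to $1$. Together $P$ and $Q$ define a holomorphic map $S_{t+1}\to S_t$, which becomes a rational map $f_t\in\F$.

Let $\psi_t:S_0\to S_t$ be the identity on $\K_p$ and $\K_q$, and the stretch $re^{i\theta}\mapsto r^{2^{-t}}e^{i\theta}$ on the annulus. Let $g:S_0\to S_0$ be given by $P$ on $\K_p$, by $Q$ on $\K_q$, and by $re^{i\theta}\mapsto re^{2i\theta}$ on the annulus. These are regarded as maps of $\hC$. Then $\psi_t$ fixes $0,1,\infty$, and
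\begin{equation}\label{eqth}
\psi_0=\id,\qquad f_t\circ\psi_{t+1}=\psi_t\circ g .
\end{equation}

\begin{lem}[Continuity in finite time]\label{Lcont}
1. The maps $\psi_t$ are orientation-preserving homeomorphisms, conformal in the interior of $\K_p\cup\K_q$. Both $\psi_t$ and $f_t$ are continuous in $t$.

2. Let $(p,q)$ converge in $\M\times\M$, such that each of the two parameters is constant or tends to a Misiurewicz parameter. Then $g$, $\psi_t$, $f_t$ converge to the corresponding maps of the limit pair, uniformly on $\hC$ and for bounded $t$. The embeddings of the two domains into $\hC$ converge locally uniformly.
\end{lem}

\begin{proof}
Near the equator, the gluing map depends continuously on $(p,q,t)$. So nearby surfaces are related by quasiconformal maps with dilatation close to $1$, which are close to the identity in both charts. Hence the normalized embeddings of the charts vary continuously, and so does $f_t$.

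In either chart, the stretch moves points by $t\log2$ in the hyperbolic metric of $\C\setminus\K_c$. By the Koebe Theorem, it moves $z$ by $O(\dist(z,\K_c))$, uniformly in $c$ and for bounded $t$. This gives item~1. If $c$ tends to a Misiurewicz parameter $c_0$, then points close to $\K_{c_0}$ are close to $\K_c$, because repelling periodic points are dense in $\K_{c_0}$. So these points are hardly moved. Away from $\K_{c_0}$, the B\"ottcher maps converge. This gives item~2.
\end{proof}

In particular, $g=f_0\circ\psi_1$ is a branched covering of degree two with critical points $0$ and $\infty$. For locally connected Julia sets, it is the usual \textbf{formal mating} up to an isotopy along the rays. So (\ref{eqth}) is the Thurston Algorithm for the formal mating, in continuous time.

\subsection{Geometric mating and the postcritically finite case}

Suppose $\K_p$ and $\K_q$ are locally connected. The \textbf{ray} $\ray(\theta)\subset S_0$ is the closure of the radial segment with argument $2\pi\theta$. It is an arc from $\K_p$ to $\K_q$. Note that $g$ fixes $\ray(0)$ pointwise. Two points are \textbf{ray-equivalent}, if they are equal or connected by a finite chain of rays. Rays landing together with a rational ray have the same preperiod. Therefore:
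\begin{equation}\label{eqdy}
\text{the postcritical points of a dyadic polynomial of order $k$ lie in $k+1$ classes.}
\end{equation}

\begin{dfn}[Geometric mating]
A map $f\in\F$ is a \textbf{geometric mating} of $P$ and $Q$, if $f\circ\psi=\psi\circ g$ for a continuous map $\psi:\hC\to\hC$ of degree one, which fixes $0,1,\infty$, is conformal in the interior of $\K_p\cup\K_q$, and whose fibers are precisely the ray-equivalence classes. We call $\psi$ its \textbf{semi-conjugation}.
\end{dfn}

Then the quotient by ray-equivalence is a sphere, and $\psi$ conjugates the induced map, the topological mating, to $f$. A quadratic map has type $(2,2,2,2)$ if and only if it has at most four postcritical points and none of them is critical; counting preimages shows that there are exactly four in that case.

\begin{thm}[Rees--Shishikura--Tan, Thurston, Jung]\label{Tpcf}
Suppose $(p,q)$ is admissible and postcritically finite.

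1. There is a geometric mating $f_*$. Its Julia set is the image of the rays.

2. Assume that $f_*$ is not of type $(2,2,2,2)$, and let $Z\supset\{0,1,\infty\}$ be finite with $f_*(Z)\subset Z$. Then the identity is an attracting fixed point of the Thurston pullback of $f_*$ on the Teichm\"uller space of $(\hC,Z)$.

3. Under the same assumption, $f_t\to f_*$ as $t\to\infty$.
\end{thm}

\begin{proof}[References for the proof]
See \cite{Re,Tan,Sh} for item~1. Item~2 is proved in \cite{DH}, and in \cite{BCT} for additional marked points. Item~3 is Theorem~4.3 of \cite{J1}; the statement for paths is included in Theorem~3.11 there.
\end{proof}

\section{Stability of the Thurston Algorithm}\label{S3}

\begin{dfn}[Base pairs and perturbations]
A \textbf{base pair} is an admissible postcritically finite pair $(p_0,q_0)$, whose geometric mating is not of type $(2,2,2,2)$. A \textbf{perturbation} of it is any $(p,q)\in\M\times\M$, such that $p=p_0$ if $p_0$ is a center, and $q=q_0$ if $q_0$ is a center.
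\end{dfn}

In Sections~\ref{S3} and~\ref{S4} a base pair is fixed. Its mating $f_*$ has the Julia set $J$, and $Z$ is the union of the $f_*$-orbits of $0,1,\infty$. The fixed point $1$ is repelling. A critical point of $f_*$ is periodic if it comes from a center, and it belongs to $J$ otherwise.

For a perturbation, let $\Omega\subset S_0$ be the union of the interiors of those filled Julia sets, whose base parameter is a center. Set $E=S_0\setminus\Omega$. Both sets are completely invariant under $g$. In the main case of two Misiurewicz parameters, we have $\Omega=\emptyset$ and $E=J=\hC$.

\subsection{Expansion on a fixed scale}

The \textbf{size} $|X|$ of a set $X\subset\hC$ is the least $s$, such that $X\subset\overline B(x,s)$ for some $x\in J$. So $\diam X\le2|X|$. Since $f_*$ expands its orbifold metric near $J$ \cite[\S19]{Mb}, there is a small $r_0>0$ such that the diameters of the components of $f_*^{-n}(\overline B(x,2r_0))$ go to $0$ as $n\to\infty$, uniformly for $x\in J$.

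For an interval $I$, the \textbf{track} of a point $z$ is the connected set $\psi_I(z)=\{\psi_t(z)\mid t\in I\}$.

\begin{lem}[Contraction of preimages]\label{Lexp}
For $0<\eps\le r_0$ there are $N\ge1$ and $\eta,\delta\in(0,\eps]$ with the following properties:

1. Let $h$ be continuous with $\|h-f_*\|\le\delta$, and let $X$ be connected. If $|h^n(X)|\le r_0$ for some $n\ge N$, or $|h^n(X)|\le\eta$ for some $n\ge0$, then $|X|\le\eps$.

2. Suppose a perturbation has $\|f_t-f_*\|\le\delta$ for $t\in I+[0,N]$. If $|\psi_I(g^N(z))|\le r_0$, then $|\psi_{I+N}(z)|\le\eps$.
\end{lem}

\begin{proof}
For $x\in J$, each component of $f_*^{-n}(\overline B(x,s))$ meets $J$. So there is an $N$, such that for connected $X$ and $n\ge N$, the bound $|f_*^n(X)|\le2r_0$ implies $|X|\le\eps$. Since $f_*$ is finite-to-one, there is an $\eta\le\eps$, such that for $n<N$, the bound $|f_*^n(X)|\le2\eta$ implies $|X|\le\eps$. Choose $\delta\le\eps$ such that every composition of $n<2N$ maps, each $\delta$-close to $f_*$, is $\eta$-close to $f_*^n$.

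This gives item~1 for $n<2N$. A larger $n$ is split into blocks with lengths in $[N,2N)$, which are treated successively from the end. Item~2 follows from $f_t\circ\dots\circ f_{t+N-1}\circ\psi_{t+N}=\psi_t\circ g^N$, which shows $|f_*^N(\psi_{I+N}(z))|\le r_0+\eta$.
\end{proof}

\begin{lem}[Points stay at rest]\label{Lrest}
There is a constant $C$, depending only on $f_*$, such that the following holds for small $\eps$, with $N$ and $\delta$ from Lemma~\ref{Lexp}. Suppose a perturbation satisfies $\|f_t-f_*\|\le\delta$ for $T\le t\le T'$, and $|\psi_{[T,T+N]}(z)|\le\eps$ for all $z\in E$. Then $\|\psi_t-\psi_T\|\le C\eps$ for $T\le t\le T'$.
\end{lem}

\begin{proof}
Assume $3\eps\le r_0$. We claim that $|\psi_{[T,s]}(z)|\le3\eps$ for $z\in E$ and $T\le s\le T'$. This is true for $s\le T+N$. If it is true for $s-N$, then Lemma~\ref{Lexp}.2 gives $|\psi_{[T+N,s]}(z)|\le\eps$. This track meets $\psi_{[T,T+N]}(z)$, so their union has size at most $3\eps$. The claim follows, and on $E$ the maps $\psi_t$ and $\psi_T$ differ by at most $6\eps$.

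Now suppose $\Omega\neq\emptyset$, say $q_0$ is a center. Its period is at least two. Fix disks $B_1$ and $B_2$ centered at $\infty$ and $f_*(\infty)$, whose closures do not meet $J$. For small $\eps$, they are disjoint from $\psi_t(E)$. They contain $\psi_t(\infty)=\infty$ and $\psi_t(g(\infty))=f_t(\infty)$, respectively. So $B_i\subset\psi_t(U_i)$ for two different components $U_1,U_2$ of $\Omega$, which are independent of $t$. Thus on any component $U$ of $\Omega$, all of the maps $\psi_t$ omit the same disk $B_i$. In a chart sending the center of $B_i$ to infinity, $\psi_t-\psi_T$ is holomorphic on $U$ and $O(\eps)$ on $\partial U\subset E$. The maximum principle completes the proof.
\end{proof}

\subsection{Uniform convergence for the base pair}

Results on uniform convergence in the postcritically finite case are announced in Remark~3.13 of \cite{J1}. We prove the version needed here.

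\begin{prop}[Convergence of homeomorphisms]\label{Pbase}
For the base pair, $\psi_t$ converges uniformly to a map $\psi_*$ with $f_*\circ\psi_*=\psi_*\circ g$ and $\psi_*(E)\subset J$.
\end{prop}

\begin{proof}
We know that $f_t\to f_*$. Let us show first that $\psi_t(E)$ lies in any given neighborhood of $J$ for large $t$. Suppose $c$ is a critical point of period $m$. The maps $F_t=f_t\circ\dots\circ f_{t+m-1}$ have a critical fixed point at $c$ and converge to $f_*^m$. So there are $T$ and a disk $D$ around $c$, on which $F_t$ reduces the distance to $c$ at least by half, for $t\ge T$. The sets $\psi_t(\Omega)$ with $T\le t\le T+m$ contain a common neighborhood of $c$, and $F_t^{-1}(\psi_t(\Omega))=\psi_{t+m}(\Omega)$. Hence $D\subset\psi_t(\Omega)$ for large $t$. Every point outside $J$ has a neighborhood mapped compactly into such a disk by an iterate of $f_*$. So every compact subset of $\hC\setminus J$ lies in $\psi_t(\Omega)$ for large $t$.

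Next, take $N$ and $\delta$ from Lemma~\ref{Lexp} for $\eps=r_0$. Choose a new $T$, such that $\|f_t-f_*\|\le\delta$ and $\psi_t(E)$ is within $r_0/2$ of $J$ for $t\ge T$. By uniform continuity there is an $a>0$ with $|\psi_{[t,t+a]}(z)|\le r_0$ for $z\in E$ and $T\le t\le T+N$. By Lemma~\ref{Lexp}.2, this holds for all $t\ge T$. Applying that lemma again with arbitrary $\eps$ shows that these sizes go to $0$ as $t\to\infty$, uniformly on $E$. The same follows for tracks over intervals of any fixed length. Now Lemma~\ref{Lrest} applies with arbitrarily small $\eps$ and arbitrary $T'$, and it gives the Cauchy property.
\end{proof}

\subsection{Local attraction and the stability theorem}

Consider a sequence $h_0,h_1,\dots$ in $\F$, and write $h_k^j=h_{k+j-1}\circ\dots\circ h_k$. Given $\eps_1>0$, a point $w$ \textbf{follows} $z\in Z$ from time $k$, if
\[
d(h_k^j(w),f_*^j(z))\le\eps_1\quad\text{for all }j\ge0,
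\]
and the two points are equal whenever $f_*^j(z)$ is a periodic critical point.

\begin{lem}[Local rigidity]\label{Lrig}
For sufficiently small $\eps_1$ the following holds. If $\|h_k-f_*\|\le\eps_1$ for all $k$, and each critical point follows itself from every time $k$, then $h_k=f_*$ for all $k$.
\end{lem}

\begin{proof}
We claim that at most one point follows $z\in Z$ from a given time. For a periodic critical point, this is part of the definition. For a repelling point of period $m$, it holds because the maps $h_k^m$ expand distances near $z$ by a uniform factor. Now assume the claim for $f_*(z)$. Then two points following $z$ from time $k$ have the same image under $h_k$. If $z$ is not critical, they are equal since $h_k$ is injective near $z$. If $z$ is critical, then $z$ follows itself, and $h_k(w)=h_k(z)$ implies $w=z$. So the claim is obtained by induction.

For $k\ge\#Z$ there is a point $u_k(z)$ following $z$ from time $k$: we have $u_k(1)=1$, and $u_k(f_*^j(c))=h_{k-j}^j(c)$ for a critical point $c$ and $j<\#Z$. The maps $u_k:Z\to\hC$ fix $0,1,\infty$, are $\eps_1$-close to the inclusion, and satisfy
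\[
h_k\circ u_k=u_{k+1}\circ f_* .
\]
Positions of marked points are local coordinates on Teichm\"uller space. In these coordinates, the relation says $u_k=\sigma(u_{k+1})$, where $\sigma$ is the Thurston pullback of $(f_*,Z)$. By Theorem~\ref{Tpcf}.2, the iterates of $\sigma$ converge to the inclusion, uniformly in a neighborhood. So $u_k=\sigma^n(u_{k+n})$ is the inclusion, and $h_k=f_*$ for $k\ge\#Z$.

Finally, suppose $h_j=f_*$ for all $j>k$. For a critical point $c$, both $h_k(c)$ and $f_*(c)$ follow $f_*(c)$ from time $k+1$. So they are equal, and $h_k=f_*$ as well.
\end{proof}

We take $\eps_1$ so small that $\{h\in\F\mid\|h-f_*\|\le\eps_1\}$ is compact. The next theorem makes no assumption on the dynamics of the perturbed polynomials, not even local connectivity.

\begin{thm}[Stability for all time]\label{Tstab}
For every $\eps>0$ there is a $T$, such that all perturbations sufficiently close to the base pair satisfy
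\[
\|f_t-f_*\|\le\eps\quad\text{and}\quad\|\psi_t-\psi_*\|\le\eps\qquad\text{for all }t\ge T .
\]
\end{thm}

\begin{proof}
It suffices to obtain the bound $(C+1)\eps$, where $\eps$ is small and $(C+1)\eps\le\eps_1$. Take $N$ and $\delta$ from Lemma~\ref{Lexp}. Choose $T$ such that the base pair has $\|f_t-f_*\|<\delta/2$ and $\|\psi_t-\psi_*\|<\eps/4$ for $t\ge T$.

By Lemma~\ref{Lcont}, a nearby perturbation has $\|\psi_t-\psi_*\|<\eps/2$ for $T\le t\le T+N$. Its set $E$ lies in a small neighborhood of the set $E$ of the base pair, so $\psi_*(E)$ is within $\eps/2$ of $J$. Hence $|\psi_{[T,T+N]}(z)|\le\eps$ on $E$. By Lemma~\ref{Lrest},
\begin{equation}\label{eqboot}
\|f_t-f_*\|\le\delta\ \text{ on }[T,T']\quad\Longrightarrow\quad\|\psi_t-\psi_*\|\le(C+1)\eps\ \text{ on }[T,T'].
\end{equation}
It remains to show $\|f_t-f_*\|<\delta$ for all $t\ge T$, when the perturbation is close enough.

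Otherwise there is a sequence of perturbations converging to the base pair, with first times $t_n\ge T$ at which the distance equals $\delta$. Lemma~\ref{Lcont} gives $t_n\to\infty$. We omit the index $n$ from the maps. Along a subsequence, the limits $h_k=\lim f_{t_n-k}$ exist for all $k\ge0$. They satisfy $\|h_k-f_*\|\le\delta$, with equality for $k=0$. For a critical point $c$ and $j\ge1$, relation (\ref{eqth}) gives
\[
h_k^j(c)=\lim_{n\to\infty}\psi_{t_n-k-j+1}(g^j(c)).
\]
Here $g$ converges to the formal mating of the base pair, so $\psi_*(g^j(c))\to f_*^j(c)$. By (\ref{eqboot}), we have $d(h_k^j(c),f_*^j(c))\le\eps_1$. If $f_*^j(c)$ is a periodic critical point, then $c$ belongs to a center and $g^j(c)=c$, so $h_k^j(c)=c=f_*^j(c)$. Thus each critical point follows itself. Lemma~\ref{Lrig} gives $h_0=f_*$, which is a contradiction.
\end{proof}

\section{Construction and convergence of matings}\label{S4}

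A perturbation is \textbf{tame}, if each of the two parameters is unchanged or belongs to $\X$. A critical point is \textbf{bound} if its parameter is unchanged, and \textbf{free} otherwise. Throughout this section $(p,q)$ is tame. By Proposition~\ref{PX}.1, the Julia sets are locally connected and $E$ is the union of all rays.

Let $\delta>0$ be a small constant, to be fixed below in terms of $f_*$ alone. We restart the algorithm at a large time $T$: replace $g$, $\psi_t$, $f_t$ with $\psi_T\circ g\circ\psi_T^{-1}$, $\psi_{T+t}\circ\psi_T^{-1}$, $f_{T+t}$, and transport all subsets of $S_0$ by $\psi_T$. This is the construction of Section~\ref{S22} with a smaller initial radius. By Theorem~\ref{Tstab} and Lemma~\ref{Lcont}, we can choose $T$ and a neighborhood of the base pair, in which:
\begin{itemize}
\item $\|g-f_*\|\le\delta$, $\|f_t-f_*\|\le\delta$, and $\|\psi_t-\id\|\le\delta$ for all $t\ge0$;
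\item every point of $E$ is within $\delta$ of $J$;
\item a bound critical point $c$ has $d(g^j(c),f_*^j(c))\le\delta$ for all $j$;
\item a parameter that has been changed is not dyadic of order $\le3$.
\end{itemize}
The third condition concerns a fixed finite orbit, and the last one excludes finitely many parameters. From now on, $(p,q)$ lies in this neighborhood.

\subsection{A nice neighborhood of the zero-ray}

The constants are chosen in three steps.

\medskip\noindent\textbf{Disks around the fixed point.}
Let $\rho$ be the multiplier of $f_*$ at $1$, and $\Delta_s$ the disk of radius $s$ in a linearizing coordinate there. Fix $2<\lambda<2|\rho|$. We claim that for small $s$ and all $m\ge1$,
\begin{equation}\label{eqnice}
\text{each component of $f_*^{-m}(\overline\Delta_{\lambda s})$ meeting $\overline\Delta_s$ is contained in $\Delta_{2s}$.}
\end{equation}
The component containing $1$ is $\overline\Delta_{\lambda s|\rho|^{-m}}$, as required. For the others, fix $s_0$ such that $\Delta_{s_0}\cap Z=\{1\}$ and all components of iterated preimages of $\Delta_{s_0}$ have size at most $r_0$. A component $Y$ of $f_*^{-m}(\Delta_{s_0})$ is a disk containing exactly one preimage of $1$. It is mapped with degree at most $4$, since an orbit in $J$ passes through each critical point at most once. If the preimage $X\subset Y$ of $\overline\Delta_{\lambda s}$ does not contain $1$, then neither does $Y$. The annulus $Y\setminus X$ has modulus at least $\frac1{8\pi}\log\frac{s_0}{\lambda s}$. So $\diam X/\dist(X,1)\to0$ uniformly as $s\to0$, which proves the claim. Fix $s$ with (\ref{eqnice}), such that $|\Delta_{2s}|\le r_0$ and $\Delta_{2s}\subset\{|z-1|<1/2\}$.

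\medskip\noindent\textbf{Two radii.}
Fix $r_1\le r_0$ with $B(1,2r_1)\subset\Delta_s$. It shall be smaller than $\dist(\Delta_s,\partial\Delta_{2s})$, than $\dist(Z\setminus J,J)$, and than all distances between different points of $Z$. Let $N_1,\eta_1,\delta_1$ be the constants of Lemma~\ref{Lexp} for $\eps=r_1/4$. Set $r=\eta_1/2$, and let $N_2,\delta_2$ be the constants for $\eps=r/20$.

\medskip\noindent\textbf{The size of the perturbation.}
Take $\delta\le\min(\delta_1,\delta_2,\eps_1)$, so $\delta\le r/20$. It shall be small enough to ensure the following:
\begin{itemize}
\item If $m<N_1$ and $g^m(x)\in\Delta_{2s}$, then $f_*^m(x)\in\Delta_{\lambda s}$.
\item $\psi_1(\Delta_{2s})$ lies in the right half-plane. So $g=f_0\circ\psi_1$ is injective on $\Delta_{2s}$.
\item $g$ has no fixed point on $\partial B(1,r_1/4)$. So $\ray(0)\subset B(1,r_1/4)$, being an arc of fixed points through $1$.
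\end{itemize}

The following set is a substitute for a puzzle piece. Its construction is adapted from Rivera-Letelier \cite{RL}.

\begin{lem}[Nice neighborhood]\label{Lnice}
There is a connected open set $V$ with $\Delta_s\subset V\subset\Delta_{2s}$ and the following property. If $n\ge n'$ and a component $W$ of $g^{-n}(V)$ meets a component $W'$ of $g^{-n'}(V)$, then $W\subset W'$.
\end{lem}

\begin{proof}
Set $O_n=\bigcup_{0\le j\le n}g^{-j}(\Delta_s)$ and $O=\bigcup_nO_n$. Let $V^n$ and $V$ be the components of $O_n$ and $O$ containing $\Delta_s$, so $V=\bigcup_nV^n$. In the situation of the lemma, $g^{n'}(W)$ is a connected subset of $O$ meeting $V$. Hence it lies in $V$, and $W\subset W'$.

We show $V^n\subset\Delta_{2s}$ by induction. Join a point of $V^n\setminus\Delta_s$ to $\partial\Delta_s$ by a path $X\subset V^n\setminus\Delta_s$. Let $m\ge1$ be minimal such that $g^m(X)$ meets $\Delta_s$. Then $g^m(X)\subset O_{n-m}$, and so $g^m(X)\subset V^{n-m}\subset\Delta_{2s}$. If $m\ge N_1$, Lemma~\ref{Lexp}.1 gives $\diam X\le r_1/2$. If $m<N_1$, then $f_*^m(X)\subset\Delta_{\lambda s}$ and (\ref{eqnice}) applies. In both cases $X\subset\Delta_{2s}$.
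\end{proof}

\subsection{Pullbacks of bounded degree}

For $z\in E$, let $D_n(z)$ be the component of $g^{-n}(B(g^n(z),r))$ containing $z$. So $g^j(D_n(z))=D_{n-j}(g^j(z))$. Since $|B(g^n(z),r)|\le r+\delta\le\eta_1$, Lemma~\ref{Lexp}.1 gives
\begin{equation}\label{eqD}
|D_n(z)|\le r_1/4\ \text{ for all }n,\qquad|D_n(z)|\le r/20\ \text{ for }n\ge N_2 .
\end{equation}
In particular, none of these sets contains both critical values. By induction, they are topological disks. Call $j$ a \textbf{hit}, if $0\le j<n$ and $g^j(D_n(z))$ contains a critical point. Denoting the number of hits by $k_n(z)$, the degree of $g^n$ on $D_n(z)$ is $2^{k_n(z)}$.

Let $\Lambda_m$ be the set of $z\in E$, whose orbit never stays in $V$ for $m$ consecutive steps. It is compact and forward invariant. The union $\Lambda=\bigcup_m\Lambda_m$ is completely invariant.

\begin{prop}[Bounded degree]\label{Pdeg}
For every $z\in E$ we have $\liminf_nk_n(z)<\infty$. This lower limit is bounded uniformly for $z\in E\setminus\Lambda$.
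\end{prop}

\begin{proof}
A bound critical point $c$ causes at most one hit. Indeed, for two hits $i<j$, both $c$ and $g^{j-i}(c)$ lie in $g^j(D_n(z))$. Then $d(f_*^{j-i}(c),c)<r_1$, so $c$ is periodic under $f_*$ and belongs to $Z\setminus J$. But $c$ is within $r_1/4$ of $J$ by (\ref{eqD}).

The orbit of a free critical point comes arbitrarily close to an endpoint of $\ray(0)$, which is fixed. So there is a number $\nu(m)$, such that the first $\nu(m)$ points of each free critical orbit include $m$ consecutive points in $B(1,r_1/2)$. By (\ref{eqD}) we have:
\begin{itemize}
\item[$(*)$] If a free critical point causes a hit $j\le n-\nu(m)$, then $m$ consecutive points among $g^j(z),\dots,g^{n-1}(z)$ lie in $B(1,r_1)\subset V$.
\end{itemize}
For $z\in\Lambda_m$ this gives $k_n(z)\le\nu(m)+2$ for all $n$.

For $z\notin\Lambda$ we use the first-entry argument familiar from puzzles. Let $V_m$ be the component of $g^{-m}(V)$ containing $1$. Then $V_m\subset V$ and $g(V_m)=V_{m-1}$. Since $g$ is injective on $V$, a point $w$ with $w,\dots,g^m(w)\in V$ belongs to $V_m$. So every orbit in $E\setminus\Lambda$ enters every $V_m$. By Lemma~\ref{Lexp}.1, we have $V_m\subset B(1,r_1)$ for $m\ge N_1$. Thus the orbit of $z$ enters $B(1,r_1)$ at arbitrarily large times.

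Fix $m$, and let $l\ge0$ be minimal with $g^l(z)\in V_m$. For $0\le j\le l+m$, let $W_j$ be the component of $g^{-(l+m-j)}(V)$ containing $g^j(z)$. For $j\ge l$ we have $W_j\subset V$, which contains no critical point. The sets $W_0,\dots,W_l$ are pairwise disjoint: otherwise Lemma~\ref{Lnice} gives $W_i\subset W_j$ for some $i<j\le l$, and then $g^{l-j+i}(z)\in V_m$ contradicts the choice of $l$. So each critical point lies in at most one $W_j$.

Let $n\ge l+m$ be minimal with $g^n(z)\in B(1,r_1)$. Then $B(g^n(z),r)\subset V$, and Lemma~\ref{Lnice} gives $g^j(D_n(z))\subset W_j$ for $j\le l+m$. So there are at most two hits $j\le l+m$. By $(*)$ and the choice of $n$, a later hit by a free critical point has $j>n-\nu(1)$. Altogether $k_n(z)\le\nu(1)+4$. Since $n\ge m$ and $m$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Equicontinuity and ray-equivalence classes}

Let $\LL$ be the set of uniform limits of $\psi_t$ along sequences $t\to\infty$.

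\begin{prop}[Limits of the homeomorphisms]\label{Plim}
1. The family $(\psi_t)_{t\ge0}$ is equicontinuous, so $\LL$ is nonempty and compact. For $\psi\in\LL$ and $z\in E$, we have $\diam\psi(D_n(z))\to0$.

2. Every $\psi\in\LL$ is conformal on $\Omega$, and its fibers are precisely the ray-equivalence classes. Each class is a point or a finite tree of rays.
\end{prop}

\begin{proof}
1. On $\Omega$ the maps $\psi_t$ are holomorphic and close to the identity, so they are equicontinuous there. For $z\in E$, choose $k$ and times $n_i$ with $k_{n_i}(z)\le k$ and $n_{i+1}\ge n_i+N_2$. Let $C_i$ be the component of $g^{-n_i}(\overline B(g^{n_i}(z),r/2))$ containing $z$. By (\ref{eqD}), $D_n(z)\subset C_i$ for $n\ge n_i+N_2$. So the annuli $A_i=D_{n_i}(z)\setminus C_i$ are disjoint and nested.

For $t\ge n_i$, the map $\psi_{t-n_i}\circ g^{n_i}\circ\psi_t^{-1}$ is rational, and at most $2^k$-to-one on $\psi_t(A_i)$. Since $\|\psi_{t-n_i}-\id\|\le r/20$, it sends each curve crossing $\psi_t(A_i)$ to a curve crossing the round annulus with center $g^{n_i}(z)$ and radii $0.6r$, $0.9r$. Denoting the modulus of the latter by $m_0$, we obtain
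\[
\operatorname{mod}\psi_t(A_i)\ge2^{-k}m_0\qquad\text{for all }t\ge n_i .
\]
All of these annuli lie in $B(z,r_1)$. By the Gr\"otzsch inequality there are $\kappa_i\to0$ with $\diam\psi_t(C_i)\le\kappa_i$ for $t\ge n_i$. Since $C_i$ is a neighborhood of $z$, and bounded times are covered by Lemma~\ref{Lcont}, item~1 follows.

2. Suppose $\psi=\lim\psi_{t_i}$. It has degree one, fixes $0,1,\infty$, and is $\delta$-close to the identity. As a uniform limit of homeomorphisms of the sphere, it is monotone: preimages of connected sets are connected. Along a subsequence, $\psi_{t_i-n}$ and $f_{t_i-n}$ converge for each $n$. So there are $\psi^{(n)}\in\LL$ and $h_n\in\F$ with $\psi^{(0)}=\psi$ and
\begin{equation}\label{eqsucc}
h_n\circ\psi^{(n)}=\psi^{(n+1)}\circ g,\qquad H_n\circ\psi=\psi^{(n)}\circ g^n,\qquad H_n=h_{n-1}\circ\dots\circ h_0 .
\end{equation}

\emph{Rays are collapsed.} Fix $\theta$. For $0<\operatorname{Re}w<2$, consider the point of $S_t=\hC$ with the coordinate $\zeta=R_t^{\,w}e^{2\pi i\theta}$. It depends holomorphically on $w$. It is the $\psi_t$-image of the point in $S_0$ with modulus $R_0^{\operatorname{Re}w}$ and argument $2\pi\theta+\operatorname{Im}w\cdot\log R_t$. So along $t_i$, these holomorphic functions converge locally uniformly to a function independent of $\operatorname{Im}w$. This function is constant, and hence $\psi$ is constant on $\ray(\theta)$.

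\emph{A fiber contains finitely many rays.} Let $Y$ be the fiber through $z\in E$. By (\ref{eqsucc}), $g^n(Y)$ lies in a fiber of $\psi^{(n)}$, so its diameter is at most $2\delta$. Since $Y$ is connected, $Y\subset D_n(z)$ for all $n$. Let $e(\theta)$ be the point of $\ray(\theta)$ on the equator, so $g(e(\theta))=e(2\theta)$. Choose $0<\omega<1/2$, such that $|\theta-\theta'|\le\omega$ implies $d(e(\theta),e(\theta'))<r/2$.

Suppose $Y$ contains rays with different angles $\theta_1,\dots,\theta_l$. The arcs $\{e(\theta)\mid|\theta-\theta_j|\le2^{-n}\omega\}$ are disjoint for large $n$. They meet $Y$ and are mapped into $B(g^n(z),r)$ by $g^n$, so they lie in $D_n(z)$. Their images are $l$ arcs of angular length $2\omega$, which cover each point of the equator at most $2^{k_n(z)}$ times. Thus $2\omega l\le2^{k_n(z)}$ for all large $n$, and Proposition~\ref{Pdeg} gives a bound for $l$.

\emph{Fibers are classes.} The map $\psi$ is not constant on a component of $\Omega$, since infinitely many rays land on its boundary. As $\psi$ is holomorphic there, a point of $\Omega$ is isolated in its fiber, and by connectedness it is the whole fiber. In particular, $\psi$ is conformal on $\Omega$. Any other fiber is a connected union of finitely many rays, and it contains every ray that it meets. So it is a single ray-equivalence class. It is a tree, because its complement is connected.
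\end{proof}

\subsection{Rigidity and convergence}

It remains to see that $\LL$ has only one element. For a homeomorphism $\phi$, define in local coordinates
\[
\operatorname{dil}_\phi(x)=\liminf_{\alpha\to0}\ \frac{\max_{|y-x|=\alpha}|\phi(y)-\phi(x)|}{\min_{|y-x|=\alpha}|\phi(y)-\phi(x)|}\ .
\]
We use the following refinement of the Heinonen--Koskela criterion; see \cite[Corollary~1.3]{KR} and \cite{BKR}.

\begin{thm}[Metric criterion for quasiconformality]\label{Tqc}
An orientation-preserving homeomorphism $\phi$ of $\hC$ is quasiconformal, if $\operatorname{dil}_\phi$ is finite everywhere and bounded outside a set of area zero.
\end{thm}

Criteria of this kind were applied to conjugations between rational maps by Przytycki--Rohde \cite{PR} and Ha\"issinsky \cite{Ha}. The proof below adapts their method, and the line field argument of McMullen \cite[Chapter~3]{McM}, to sequences of rational maps.

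\begin{prop}[Rigidity]\label{Prig}
Let $\LL'$ be either $\LL$, or $\LL$ together with the semi-conjugation of some geometric mating of $P$ and $Q$. Then $\LL'$ has only one element.
\end{prop}

\begin{proof}
The set $\LL'$ is compact. Each of its elements has a sequence (\ref{eqsucc}) within $\LL'$; for a semi-conjugation, the sequence is constant. All elements have the same fibers, so they descend to homeomorphisms from one quotient space to $\hC$. Hence the maps $\phi=\chi\circ\psi^{-1}$ with $\psi,\chi\in\LL'$ form a compact family $\mathcal H$ of orientation-preserving homeomorphisms. Each $\phi$ fixes $0,1,\infty$ and is conformal on $\psi(\Omega)$. We must show that it is conformal everywhere.

Fix $\psi$ and $\chi$, with rational maps $H_n$ and $H_n'$ according to (\ref{eqsucc}); primes will always refer to $\chi$. Then $H_n'\circ\phi=\phi^{(n)}\circ H_n$, where $\phi^{(n)}=\chi^{(n)}\circ(\psi^{(n)})^{-1}\in\mathcal H$.

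\medskip\noindent\textbf{Step 1: rescaling.}
The fibers have diameter at most $2\delta<r$. By compactness there is a small $r_2>0$, such that the preimage of any disk of radius $r_2$ under any element of $\LL'$ has diameter less than $r$.

Take $z\in E$ and $x=\psi(z)$, and let $n\to\infty$ through times with $k_n(z)\le k$. Let $U_n$ be the component of $H_n^{-1}(B(H_n(x),r_2))$ containing $x$. For $j\le n$, the $\psi^{(j)}$-preimage of $H_j(U_n)$ is connected, contains $g^j(z)$, and is mapped into $B(g^n(z),r)$ by $g^{n-j}$. So it lies in $g^j(D_n(z))$. The maps $\psi^{(j)}$ send the critical points and values of $g$ to those of the rational maps. It follows that $U_n$ is a disk, on which $H_n$ has degree at most $2^k$. Moreover, $\diam U_n\to0$ by Proposition~\ref{Plim}.1, which extends to $\LL'$ by composition with a homeomorphism from $\mathcal H$.

In a local coordinate, let $\alpha_n$ be the distance from $x$ to $\partial U_n$. Set
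\[
G_n(\zeta)=H_n(x+\alpha_n\zeta),\qquad\zeta\in\D .
\]
This is the composition of three maps: a univalent self-map of $\D$ fixing $0$, whose derivative there is at least $1/4$ by the Koebe Theorem; a Blaschke product of degree at most $2^k$ fixing $0$; and a M\"obius map onto a disk of radius $r_2$, sending $0$ to its center. So $G_n$ belongs to a compact family $\mathcal G_k$ of non-constant holomorphic maps. Define $\alpha_n'$ and $G_n'\in\mathcal G_k$ in the same way for $\chi$ and $\phi(x)$. Then
\begin{equation}\label{eqresc}
\phi_n(\zeta)=\frac{\phi(x+\alpha_n\zeta)-\phi(x)}{\alpha_n'}\qquad\text{satisfies}\qquad G_n'\circ\phi_n=\phi^{(n)}\circ G_n
\end{equation}
whenever $\zeta$ and $\phi_n(\zeta)$ are in $\D$.

Write $\D_b=\{|\zeta|<b\}$. By compactness there is a $b_0>0$, such that each map in $\mathcal G_k$ sends each path in $\overline\D_{1/2}$ from $0$ to the boundary to a set of diameter at least $b_0$. There is a $0<b_1<1/2$ with $\diam\phi^{(n)}(G_n(\D_{b_1}))<b_0$. So (\ref{eqresc}) gives $\phi_n(\D_{b_1})\subset\D_{1/2}$. The same argument for $\phi_n^{-1}$, with $b_1$ in place of $1/2$, gives a $b_2>0$ with
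\begin{equation}\label{eqround}
\D_{b_2}\subset\phi_n(\D_{b_1})\subset\D_{1/2}.
\end{equation}
These constants depend on $z$ only through $k$, and $\operatorname{dil}_\phi(x)\le1/(2b_2)$. By Proposition~\ref{Pdeg}, $\operatorname{dil}_\phi$ is finite everywhere and bounded outside $\psi(\Lambda)$.

\medskip\noindent\textbf{Step 2: $\phi$ is quasiconformal.}
By Theorem~\ref{Tqc}, it suffices to show that $\psi(\Lambda_m)$ has area zero. Otherwise apply Step~1 at a density point $x=\psi(z)$ with $z\in\Lambda_m$. Along a subsequence, $G_n\to G$ and $\psi^{(n)}\to\psi^\infty\in\LL'$. The set of $\zeta\in\D$ with $G_n(\zeta)\notin\psi^{(n)}(\Lambda_m)$ has area going to $0$. So the open set $G(\D)$ is contained in $\psi^\infty(\Lambda_m)$.

Its $\psi^\infty$-preimage is open and meets $E$, so it meets a ray with a dyadic angle. This ray is equivalent to a point of $\Lambda_m$. Iterating $g$, we find a point of $\Lambda_m$ in the class of $\ray(0)$. But this class is forward invariant and has diameter at most $2\delta$, so the orbit of that point stays in $V$ forever. This is a contradiction.

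\medskip\noindent\textbf{Step 3: $\phi$ is conformal.}
Otherwise there is an $x\in\psi(E)$, where $\phi$ has an invertible derivative with Beltrami coefficient $\mu\neq0$. Apply Step~1 there. By (\ref{eqround}), $\alpha_n/\alpha_n'$ is bounded away from $0$ and $\infty$. Along a subsequence, $\phi_n$ converges to an invertible real-linear map with Beltrami coefficient $\mu$, and $G_n$, $G_n'$, $\psi^{(n)}$, $\chi^{(n)}$ converge as well. Replace $\psi$ and $\chi$ with the latter two limits, and choose new sequences (\ref{eqsucc}) for them.

By (\ref{eqresc}), there is now a non-constant holomorphic map $G$ with $G(0)\in\psi(E)$, such that $\phi\circ G$ has the constant Beltrami coefficient $\mu$ on $\D_{b_1}$. Set $\Theta_n=H_n\circ G$ on this disk. Then $\phi^{(n)}\circ\Theta_n=H_n'\circ\phi\circ G$ has the Beltrami coefficient $\mu$ for every $n$.

The open set $\psi^{-1}(G(\D_{b_1/2}))$ contains a ray, so it contains an arc of the equator. Hence there is an $n_0$ with $\Theta_n(\D_{b_1/2})\supset\psi^{(n)}(E)$ for $n\ge n_0$. If $\Omega\neq\emptyset$, this open set meets $\psi^{(n)}(\Omega)$ as well. But $\phi^{(n)}$ is conformal there, which contradicts $\mu\neq0$. So $\Omega=\emptyset$ and $\Theta_n(\D_{b_1/2})=\hC$.

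Thus for $n\ge n_0$, the line field of $\phi^{(n)}$ is the image of a parallel line field under $\Theta_n$. Suppose $\Theta_n$ has local degree $m$ at a preimage of $y$. The local deck transformation preserves the parallel field, so its derivative $e^{2\pi i/m}$ is real, and $m\le2$. The image field has index $0$ at $y$ if $m=1$, and index $1/2$ if $m=2$. So $m$ depends only on $y$. Let $\Pi_n$ be the set of points $y$ with $m=2$. It is finite, since $\Theta_n$ has finitely many critical points in $\D_{b_1/2}$. Comparing local degrees in $\Theta_{n+1}=h_n\circ\Theta_n$ gives a disjoint union
\[
h_n^{-1}(\Pi_{n+1})=\Pi_n\,\dot\cup\,\{0,\infty\},\qquad\text{so}\qquad2\,\#\Pi_{n+1}-2=\#\Pi_n+2 .
\]
The integer $\#\Pi_n-4$ is halved in each step, so it is $0$. Now $\Pi_n$ contains $\psi^{(n)}(g^j(c))$ for both critical points $c$ and $1\le j\le n-n_0$. Therefore the postcritical points of $g$ lie in at most four ray-equivalence classes, and none of these contains a critical point.

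For the base pair itself, this means type $(2,2,2,2)$, which is excluded. For any other pair there is a free critical point. If its orbit is infinite, it meets infinitely many classes by Proposition~\ref{Plim}.2. If the orbit is finite, the parameter is dyadic of order at least $4$, and there are at least five classes by (\ref{eqdy}). This contradiction shows that every $\phi\in\mathcal H$ is conformal, so it is the identity.
\end{proof}

\begin{thm}[Existence, uniqueness, and convergence]\label{Tloc}
Every base pair has a neighborhood, in which each tame perturbation $(p,q)$ satisfies:

1. Every ray-equivalence class is a point or a finite tree.

2. The geometric mating $f$ of $P$ and $Q$ exists. Both $f$ and its semi-conjugation $\psi$ are unique.

3. Equipotential gluing converges: $f_t\to f$ and $\psi_t\to\psi$ uniformly as $t\to\infty$.
\end{thm}

\begin{proof}
By Propositions~\ref{Plim} and~\ref{Prig}, the equicontinuous family $\psi_t$ has a single limit $\psi$. The maps $f_t$ stay in a compact subset of $\F$, and every accumulation point $f$ satisfies $f\circ\psi=\psi\circ g$. Since $\psi$ is surjective, this determines $f$, so $f_t\to f$. By Proposition~\ref{Plim}.2, item~1 holds and $f$ is a geometric mating. The semi-conjugation of any geometric mating equals $\psi$ by Proposition~\ref{Prig}. Finally, undoing the restart composes $\psi_t$ and $\psi$ with one fixed homeomorphism, which respects the rays and is conformal on $\Omega$.
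\end{proof}

\section{Generic matings and continuity}\label{S5}

Recall that $\A$ is the set of pairs in $\partial\M\times\partial\M$ from non-conjugate limbs. It carries the product of the harmonic measures.

\begin{thm}[The mating conjecture holds generically]\label{Tgen}
1. There is an open dense set $\mathcal U\subset\A$, such that the conclusions of Theorem~\ref{Tloc} hold for all $(p,q)\in\mathcal U$ with $p,q\in\X$. These pairs are residual in $\A$. They have full measure in $\mathcal U$, and positive measure in every nonempty open subset of $\A$.

2. Fix a postcritically finite $q\neq0$, and let $\A_q$ be the set of $p\in\partial\M$ with $(p,q)$ admissible. There is an open dense set $\mathcal U_q\subset\A_q$, such that the same conclusions hold for all $p\in\mathcal U_q\cap\X$. These parameters are residual in $\A_q$ and have full harmonic measure in $\mathcal U_q$.
\end{thm}

\begin{proof}
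Suppose $(p_0,q_0)$ is admissible and postcritically finite, and $p_0$ is dyadic of order at least $4$. By (\ref{eqdy}), the mating has at least five postcritical points, so this is a base pair.

By Proposition~\ref{PX}.2, base pairs of two Misiurewicz parameters are therefore dense in $\A$. Let $\mathcal U$ be the union of their open neighborhoods from Theorem~\ref{Tloc}, intersected with $\A$. A pair in $\mathcal U$ with $p,q\in\X$ is a tame perturbation, so that theorem applies. The statements on category and measure follow from Proposition~\ref{PX}, since harmonic measure has the support $\partial\M$. For item~2, use the base pairs $(p_0,q)$, and perturb only the first parameter.
\end{proof}

For almost every pair in $\mathcal U$, both critical orbits of the mating are dense in the sphere, because $\psi(\K_p)=\psi(\K_q)=\hC$. In item~2 with a center $q$ of period $n$, the matings belong to the curve $V_n$ of quadratic rational maps with an $n$-periodic critical point. Here $q$ may be primitive, so that no bubble rays are available.

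Mating is known to be discontinuous in general, by examples of Epstein and Jung \cite{Q,J2}. The stability theorem excludes this at Misiurewicz parameters.

\begin{thm}[Continuity at Misiurewicz pairs]
Suppose $(p_0,q_0)$ is a base pair of two Misiurewicz parameters, and $(p_n,q_n)\to(p_0,q_0)$. Assume that each $(p_n,q_n)$ is either a tame perturbation or a base pair itself, for example an admissible pair of centers. Then the geometric matings exist for large $n$ and converge to the mating of $(p_0,q_0)$. The semi-conjugations converge uniformly.
\end{thm}

\begin{proof}
For large $n$, the mating of $(p_n,q_n)$ and its semi-conjugation are the limits of $f_t$ and $\psi_t$. This is Theorem~\ref{Tloc}, applied with the base pair $(p_0,q_0)$ or $(p_n,q_n)$, respectively. Now let $t\to\infty$ in Theorem~\ref{Tstab} for $(p_0,q_0)$.
\end{proof}

\section{Conclusion}

Equipotential gluing constructs the geometric mating of a generic admissible pair, and no candidate for the rational map is needed in advance. The results have the following limitations.
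\begin{description}
\item[Full measure] is obtained only within $\mathcal U$. The neighborhoods in Theorem~\ref{Tstab} come from compactness, and their size is not estimated. To mate almost every admissible pair geometrically, it would suffice to show that the closed nowhere dense set $\A\setminus\mathcal U$ has measure zero.
\item[The condition on the critical orbits] is used in Section~\ref{S4} only. For an arbitrary pair near a Misiurewicz base pair, $f_t$ and $\psi_t$ have small oscillation as $t\to\infty$, but neither convergence nor the existence of a mating is claimed.
\item[Type $(2,2,2,2)$] is excluded for base pairs, because the Thurston pullback has a neutral fixed point in that case. This does not affect the generic statements, since the remaining base pairs are dense.
\end{description}

\end{document}
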